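\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\uf}{\mathrm{uf}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
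\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Hom}{Hom}

\title[Universal positivity of Wilson lines and loops]{Universal Laurent positivity of Wilson lines and Wilson loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a semisimple adjoint group and $\Sigma$ a marked surface. We prove the conjecture of Ishibashi--Oya that the matrix coefficients of Wilson lines, in a suitable basis of each representation, and the traces of Wilson loops are positive Laurent polynomials in every cluster chart of the moduli space $\cP_{G,\Sigma}$. The curves may have self-intersections, and the surface may have punctures. The proof uses a cutting argument for theta functions, similar to the cutting trick of Ishibashi--Yuasa for $\mathfrak{sp}_4$-webs, and removes self-intersections by passing to a finite cover. For the latter step we show that every theta function of a finite cover restricts to a sum of theta functions, provided that the base is not a once-punctured closed surface. The remaining surfaces are handled by lifting mutation sequences to unbranched covers.
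\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a complex semisimple group of adjoint type. The moduli space $\cP_{G,\Sigma}$ of framed $G$-local systems with pinnings on a marked surface $\Sigma$ has a cluster Poisson structure \cite{FG06,GS19}. Its atlas contains an explicit chart for each decorated triangulation. In higher rank the mutation class is usually of infinite mutation type, and most charts have no known geometric description. A function is called \emph{universally positive} if it is a Laurent polynomial with non-negative integer coefficients in every cluster chart.

Positivity in the charts of triangulations is well understood. Fock--Goncharov \cite{FG06} proved it for traces of monodromies when $G=PGL_n$. Ishibashi--Oya \cite{IO} proved it for every $G$, both for traces and for matrix coefficients of \emph{Wilson lines}, the parallel transports along arcs between boundary intervals. Ishibashi--Yuasa \cite{IY} obtained a quantum version for elevation-preserving $\mathfrak{sp}_4$-webs.

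Ishibashi--Oya conjectured that Wilson lines and traces are positive in all the other charts as well \cite[Conjecture 3]{IO}. For traces this holds in type $A_1$ \cite{FG06}. In that type, Mandel--Qin \cite{MQ} moreover identified bracelets with the theta functions of Gross--Hacking--Keel--Kontsevich \cite{GHKK}. For general $G$, Ishibashi--Oya--Shen \cite{IOS} showed that the generalized minors of \emph{simple} Wilson lines are cluster monomials, which settles the conjecture for the extremal matrix coefficients along simple arcs.

\subsection{Positivity in all cluster charts}
Our main result is the conjecture in full. We write $g_c\colon\cP_{G,\Sigma}\to G$ for the Wilson line along an arc class $c$, and $\tr_V(\gamma)$ for the trace in a representation $V$ of the monodromy along a loop $\gamma$. We call $\Sigma$ \emph{exceptional} if it is closed and has exactly one puncture.

\begin{introthm}[Universal positivity: Sections \ref{sec:lines}--\ref{sec:exceptional}]\label{thm:main}
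Every finite-dimensional representation $V$ of $G$ has a basis $\bB$, with dual basis $\bF$, such that the following functions on $\cP_{G,\Sigma}$ are universally positive for every marked surface $\Sigma$:
\begin{enumerate}
\item the matrix coefficients $\langle f,g_c v\rangle$, for $f\in\bF$, $v\in\bB$ and any non-trivial arc class $c$;
\item the traces $\tr_V(\gamma)$, for any free loop $\gamma$.
\end{enumerate}
If $\Sigma$ is not exceptional, each of these functions is a finite sum of theta functions.
\end{introthm}

An arc class is \emph{trivial} if it can be contracted into a boundary interval. Its Wilson line is a constant lift of the longest element of the Weyl group, and has to be excluded. All our statements concern the classical limit $q=1$.

The proof has parallels with \cite{IY}. There, a simple Wilson line is recognized as a cluster variable because it lies in an embedded quadrilateral. The \emph{cutting trick} writes a strand crossing an edge as a positive sum of products of half-strands, and strands that visit the same triangle are kept apart by their elevations. For general $G$ we use theta functions in place of webs. The half-strands resemble certain theta functions on a triangle, and these define the basis $\bF$. A similar cutting argument then gives all the matrix coefficients along a simple arc. The elevations are analogous to the sheets of a finite cover.

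\subsection{Theta functions and finite covers}
Every curve has a simple lift to some finite cover $\wt\Sigma\to\Sigma$. Pulling back local systems gives a map $\cP_{G,\Sigma}\to\cP_{G,\wt\Sigma}$, and we denote by $\rho$ the restriction of functions along it. The difficulty is that a mutation sequence on $\Sigma$ need not lift to $\wt\Sigma$, because the two arrows of a cancelled $2$-cycle may fail to cancel upstairs. The following result gets around this.

\begin{introthm}[Restriction of theta functions: Section \ref{subsec:covers}]\label{thm:cover}
Let $\wt\Sigma\to\Sigma$ be a finite cover, possibly branched at the punctures, of a non-exceptional marked surface. Then $\rho$ sends each theta function on $\cP_{G,\wt\Sigma}$ to a finite sum of theta functions on $\cP_{G,\Sigma}$.
\end{introthm}

The reason is that the Donaldson--Thomas transformation, computed by Goncharov--Shen \cite{GS18,GS19}, commutes with covers, and it determines all the wall-crossing automorphisms by the unique factorization principle of Kontsevich--Soibelman \cite{KS}. Restrictions of scattering diagrams along coverings were studied earlier by Mandel--Qin \cite{MQ} for unfoldings, and by Chen--Mandel--Qin \cite{CMQ} for quivers with potential admitting a nice grading. Both works apply them to surfaces in type $A_1$. Our argument requires neither an unfolding nor a potential.

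On an exceptional surface the Donaldson--Thomas transformation need not be a cluster transformation. There we use a second result.

\begin{introthm}[Lifting of cluster charts: Section \ref{sec:exceptional}]\label{thm:unfold}
Let $\Sigma$ be a closed marked surface of positive genus, and $\wt\Sigma\to\Sigma$ a finite cover which is unbranched at the punctures. For every cluster chart $(X_i)$ on $\cP_{G,\Sigma}$ there is a cluster chart $(\wt X_j)$ on $\cP_{G,\wt\Sigma}$ such that each $\rho(\wt X_j)$ is one of the $X_i$.
\end{introthm}

\subsection*{Organization of the paper}
Section \ref{sec:theta} treats theta functions for an arbitrary seed. In Section \ref{sec:moduli} we apply this to cutting, gluing and covering of surfaces, and prove Theorem \ref{thm:cover}. Sections \ref{sec:lines} and \ref{sec:loops} prove Theorem \ref{thm:main} for lines and for loops on non-exceptional surfaces. Section \ref{sec:exceptional} proves Theorem \ref{thm:unfold} and completes the proof of Theorem \ref{thm:main}.

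\subsection*{Notation on surfaces and groups}
A \emph{marked surface} is a compact oriented surface with a non-empty finite set of marked points, at least one on each boundary component. The marked points are called \emph{punctures} in the interior and \emph{special points} on the boundary. The special points divide the boundary into \emph{boundary intervals}. We only use ideal triangulations without self-folded triangles, and we assume that one exists. Surfaces are connected unless they arise by cutting. A \emph{decoration} of a triangulation assigns to each triangle a corner and a reduced word of the longest element $w_0$ of the Weyl group $W$. A \emph{finite cover} of $\Sigma$ is a finite covering of the complement of the punctures, with the punctures filled in again.

We fix opposite Borel subgroups $B^\pm=HU^\pm$ of $G$, root subgroups $x_s,y_s$ and fundamental coweights $\varpi_s^\vee$. For dominant $\lambda\in X^*(H)$, let $V(\lambda)$ be the irreducible representation with highest weight vector $v_\lambda$. Let $f_\lambda\in V(\lambda)^*$ take the value $1$ on $v_\lambda$ and vanish on the other weight spaces.

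\section{Theta positivity}\label{sec:theta}

\subsection{Scattering diagrams and theta functions}
A seed $\sfs$ consists of a lattice $N=\bigoplus_{i\in I}\bZ e_i$ with a skew form $\{\ ,\ \}$, multipliers $d_i$, and a set $I_\uf\subset I$ of unfrozen indices. Put $\ve_{ij}=\{e_i,e_j\}d_j$ and $X_i=X^{e_i}$. The mutation at $k\in I_\uf$ is
\[
X'_k=X_k^{-1},\qquad X'_i=X_iX_k^{[\ve_{ik}]_+}(1+X_k)^{-\ve_{ik}}\quad(i\ne k).
\]
Let $\cO_{\mathrm{cl}}$ be the algebra of functions that are Laurent polynomials in every cluster chart. For $J\subset I_\uf$, let $N_J$ be the span of the $e_j$ with $j\in J$. Let $N^+$ be the set of non-zero non-negative integral combinations of the unfrozen $e_i$. Set
\[
M_\bR=\Hom(N_{I_\uf},\bR),\qquad p\colon N\to M_\bR,\quad p(n)=\{n,\cdot\}.
\]
Let $\fm$ be the maximal ideal of $\bC[[X_i\mid i\in I_\uf]]$, and $\cR$ the ring generated by this power series ring and $\bC[N]$.

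The cluster scattering diagram of \cite{GHKK} is a collection of walls in $M_\bR$, finite modulo each power of $\fm$. Each wall lies in a hyperplane $n^\perp$ with $n\in N^+$ primitive. Crossing it acts on $\cR$ by $X^m\mapsto X^mh^{\pm\{m,n'\}}$, where $h\in1+X^n\bC[[X^n]]$ and $n'$ is a positive multiple of $n$.

Call $Q\in M_\bR$ \emph{generic} if it lies on none of the hyperplanes $n^\perp$, $n\in N^+$. Let $C^+$ and $C^-$ be the open positive and negative orthants. For generic $Q$, the product of the wall-crossings along a path from $C^+$ to $Q$ is an automorphism $\fp_Q$ of $\cR$, independent of the path. It satisfies $\fp_Q(X^m)\in X^m(1+\fm)$. We write $\fp_-=\fp_Q$ for $Q\in C^-$.

We use the following facts.

\begin{itemize}
\item[(T1)] For $u\in N$ there is a theta function $\vartheta_u\in X^u(1+\fm)$, equal to $X^u$ if $p(u)=0$. Each $\fp_Q(\vartheta_u)$ has non-negative integer coefficients. The coefficient of $X^{u'}$ in $\fp_Q(\vartheta_u)$ is $\delta_{u,u'}$ when $Q$ is close enough to $p(u')$ \cite[Sections 3 and 6]{GHKK}.

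\item[(T2)] Let $(X'_i)$ be any cluster chart. Then $X'_i$ is $X^{c_i}$ times a ratio of polynomials in $1+\fm$, and $(c_i)$ is a basis of $N$. The \emph{chamber} of the chart is the cone where all $c_i$, $i\in I_\uf$, are positive. For generic $Q$ in the chamber, $\fp_Q(X'_i)=X^{c_i}$. If a monomial $\prod_i(X'_i)^{a_i}$ belongs to $\cO_{\mathrm{cl}}$, then $p(\sum_i a_ic_i)$ lies in the closure of the chamber \cite[Sections 4, 5 and 7]{GHKK}.

\item[(T3)] The theta functions that are Laurent polynomials are universally positive. As a set of functions, they do not depend on the initial seed \cite[Section 7]{GHKK}.

\item[(T4)] Let $\sfs_J$ be obtained by freezing all the indices outside $J\subset I_\uf$. The walls for $\sfs$ with normal vector in $N_J$ are the pull-backs of the walls for $\sfs_J$. This follows from the uniqueness of the diagram, since discarding the other walls preserves consistency; cf.\ \cite{Mul}. In particular, the theta function $\vartheta_u^J$ of $\sfs_J$ is the sum of the terms of $\vartheta_u$ with exponents in $u+N_J$.

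\item[(T5)] (Valuative independence \cite[Theorem 1.1]{CMMM}.) If $f=\sum_u a_u\vartheta_u$ is a finite linear combination of theta functions that are Laurent polynomials, and $a_u\neq0$, then the Newton polytopes satisfy $\Newt(\vartheta_u)\subset\Newt(f)$. By (T3), this holds in every cluster chart.
\end{itemize}

Here is one more consequence of (T4). Let $Q$ be generic for $\sfs_J$, and extend it to $Q_t\in M_\bR$ by the value $t$ on the other unfrozen $e_i$. Modulo a fixed power of $\fm$, only walls with normal vector in $N_J$ separate $Q_t$ from $C^+$ when $t$ is large. Hence the automorphisms for $\sfs_J$ are
\begin{equation}\label{eq:freeze}
\fp^J_Q=\lim_{t\to\infty}\fp_{Q_t},
\end{equation}
where $t$ runs over the values for which $Q_t$ is generic.

\begin{dfn}
A Laurent polynomial is \emph{theta-positive} if it is a finite sum of theta functions, with repetitions allowed.
\end{dfn}

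The summands are then Laurent polynomials by (T1). So a theta-positive function is universally positive, and the notion does not depend on the initial seed. The following criterion is due to Mandel \cite{Man}.

\begin{lem}\label{lem:atomic}
A Laurent polynomial $f$ has a unique $\fm$-adically convergent expansion $f=\sum_u a_u\vartheta_u$, and $a_u$ is the coefficient of $X^u$ in $\fp_Q(f)$ for generic $Q$ close to $p(u)$. Moreover, $f$ is theta-positive if and only if $\fp_Q(f)$ has non-negative integer coefficients for every generic $Q$.
\end{lem}

\begin{proof}
The expansion exists and is unique because $\vartheta_u\in X^u(1+\fm)$. Only finitely many of its terms can contribute to a given monomial, so the description of $a_u$ follows from (T1). If all the $a_u$ are non-negative integers, there is no cancellation in the expansion, and it must be finite. The converse is part of (T1).
\end{proof}

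\subsection{The covering lemma}
Let $\wt\sfs$ and $\sfs$ be seeds without frozen indices, and let $\pi\colon\wt I\to I$ be a map. Extend it linearly by $\pi(\wt e_j)=e_{\pi(j)}$, and let $\pi^*\colon M_\bR\to\wt M_\bR$ be the dual map. Since $\pi(\wt N^+)\subset N^+$, the map $\pi^*$ preserves genericity, and $\wt X^n\mapsto X^{\pi(n)}$ defines a continuous homomorphism $\rho\colon\wt\cR\to\cR$.

\begin{lem}[The covering lemma]\label{lem:covering}
If $\rho\circ\wt\fp_-=\fp_-\circ\rho$, then $\rho\circ\wt\fp_{\pi^*Q}=\fp_Q\circ\rho$ for every generic $Q$.
\end{lem}

\begin{proof}
Let $\fa_\pm\subset\fm$ be the closed span of the $X^n$ with $n\in N^+$ and $\pm\langle n,Q\rangle>0$. Each is closed under multiplication, and $\fa_+\cap\fa_-=0$. Define $\wt\fa_\pm$ in the same way using $\pi^*Q$, so that $\rho(\wt\fa_\pm)\subset\fa_\pm$.

Write $\fp_-=b\circ a$, where $a=\fp_Q$ and $b$ is the product of the wall-crossings from $Q$ to $C^-$. A straight segment from $C^+$ to $Q$ meets $n^\perp$ only if $\langle n,Q\rangle<0$. A straight segment from $Q$ to $C^-$ meets it only if $\langle n,Q\rangle>0$. Therefore
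\[
a^{\pm1}(X^m)\in X^m(1+\fa_-),\qquad b^{\pm1}(X^m)\in X^m(1+\fa_+)\qquad(m\in N).
\]
In particular, $a$ preserves $\fa_-$ and $b$ preserves $\fa_+$. We factor $\wt\fp_-=\wt b\circ\wt a$ at $\pi^*Q$ in the same way. The hypothesis becomes
\[
b^{-1}\circ\rho\circ\wt b=a\circ\rho\circ\wt a^{-1}.
\]
The left side sends $\wt X^m$ into $X^{\pi(m)}(1+\fa_+)$, and the right side sends it into $X^{\pi(m)}(1+\fa_-)$. So both send it to $X^{\pi(m)}$, and $a\circ\rho=\rho\circ\wt a$.
\end{proof}

\section{Cutting, gluing and covering of surfaces}\label{sec:moduli}

\subsection{The moduli space and Wilson lines}
A point of $\cP_{G,\Sigma}$ is a $G$-local system with an invariant flag at each puncture, a flag at each special point, and a pinning on each boundary interval. The two flags at the ends of a boundary interval are required to be opposite, and a pinning amounts to a lift of one of them to $G/U^+$. A pinning trivializes the local system along its interval. Forgetting the pinnings gives the moduli space $\cX_{G,\Sigma}$, whose seeds are obtained by deleting the frozen indices. We recall what we need from \cite{GS19,IO,Shen}.

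\begin{itemize}
\item[(M1)] Each decorated triangulation gives a cluster chart, whose indices sit on the edges and in the triangles. The indices on the boundary are frozen. The coordinates and the form are defined locally, so they are compatible with finite covers. If $\Sigma'$ is obtained by cutting $\Sigma$ along some edges, there is a gluing map $q\colon\cP_{G,\Sigma'}\to\cP_{G,\Sigma}$. Its pull-back sends a coordinate on a cut edge to the product of its two copies, and preserves the other coordinates. The corresponding injection of lattices preserves the form \cite{GS19}.

\item[(M2)] We have $\cO(\cP_{G,\Sigma})=\cO_{\mathrm{cl}}$ \cite[Theorem 1.1]{Shen}. If $\Sigma$ is not exceptional, the theta functions form a basis of this algebra \cite{GS19,GHKK}.

\item[(M3)] Suppose that $\Sigma$ is not exceptional, and that its genus and its number of marked points add up to at least $3$. Let $\Phi$ be the birational automorphism of $\cX_{G,\Sigma}$ that shifts the special points by one step, applies the involution $*$ of $G$ induced by $-w_0$, and replaces the flag at each puncture by the opposite invariant flag. Then $\Phi$ is the cluster Donaldson--Thomas transformation \cite{GS18,GS19}. This means that for any initial chart $(X_i)$, the functions $\Phi^*X_i$ form a cluster chart with $c_i=-e_i$ in (T2). (With the opposite sign convention, use $\Phi^{-1}$ throughout.)

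\item[(M4)] An arc class $c$ from a boundary interval $E$ to a boundary interval $E'$ has a Wilson line $g_c\colon\cP_{G,\Sigma}\to G$ \cite{IO}. In the trivialization at $E$, the point $g_cU^+\in G/U^+$ is the lift, determined by the pinning of $E'$, of the flag at the left end of $E'$ as seen along $c$. Wilson lines are multiplicative under gluing. The monodromy along a loop is conjugate to the Wilson line of the arc obtained by cutting the loop. The torus $H$ acts on the pinning of a boundary interval by rescaling the frozen coordinates there. This action multiplies the Wilson lines starting or ending there by elements of $H$, on the left or right respectively. It does not change the other Wilson lines or the traces.

\item[(M5)] On a triangle, the Wilson line $b_L$ of a left turn lies in $B^+$, and the Wilson line $b_R$ of a right turn lies in $B^-$. The characters of their $H$-components are Laurent monomials in every chart. For a decoration adapted to the corner, $b_L$ is a product that begins with $\prod_s\varpi_s^\vee(X_{i_s})$, where the $i_s$ are the indices on the incoming side, and continues with factors of the forms $\varpi_s^\vee(X_i)$ and $x_s(1)$. The same holds for $b_R$ with $y_s(1)$ in place of $x_s(1)$ \cite{IO}.
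\end{itemize}

We call a Laurent polynomial \emph{homogeneous} if each frozen coordinate has the same exponent in all its terms. By (M4), traces are homogeneous, and so is $\langle f,g_cv\rangle$ when $f$ and $v$ are weight vectors.

\subsection{Cutting and gluing}
Let $\Sigma'$ and $q$ be as in (M1). The theta functions on a disconnected surface are the products of theta functions on its components.

\begin{lem}[The cutting trick]\label{lem:cut}
If $f$ is theta-positive on $\cP_{G,\Sigma}$, then $q^*f$ is theta-positive on $\cP_{G,\Sigma'}$.
\end{lem}

\begin{proof}
Let $J$ be the set of unfrozen indices of $\Sigma'$. By \eqref{eq:freeze} and Lemma \ref{lem:atomic}, $f$ is theta-positive for $\sfs_J$. The lattice map underlying $q^*$ preserves the form and is the identity on $N_J$. So it takes the theta functions of $\sfs_J$ to theta functions on $\cP_{G,\Sigma'}$.
\end{proof}

The next lemma is a partial converse. It is a variant of the extension theorem of \cite{CMMM}.

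\begin{lem}[The gluing lemma]\label{lem:glue}
Suppose that $\Sigma$ is not exceptional, and let $S$ be a component of $\Sigma'$. Let $f=\sum_u a_u\vartheta_u\in\cO(\cP_{G,\Sigma})$, with all $a_u\neq0$. Assume that $q^*f=f_S\cdot m$, where $f_S\in\cO(\cP_{G,S})$ is homogeneous and $m$ is a Laurent monomial in the coordinates of the other components. Then the $m^{-1}q^*\vartheta_u$ are distinct theta functions on $\cP_{G,S}$. In particular, $f$ is theta-positive, or is a single theta function, if and only if $f_S$ is.
\end{lem}

\begin{proof}
Let $J$ be the set of unfrozen indices of $S$. By assumption, the exponents of $f$ lie in one coset of $N_J$. By (T5), the exponents of each $\vartheta_u$ lie in the same coset. Hence $\vartheta_u=\vartheta_u^J$ by (T4). As in the previous proof, $q^*\vartheta_u^J$ is a theta function of the seed of $\Sigma'$ frozen outside $J$. Such a function is a theta function on $\cP_{G,S}$ times a monomial in the other coordinates, and the coset forces this monomial to be $m$. The functions are distinct because $q^*$ is injective.
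\end{proof}

\subsection{Finite covers}\label{subsec:covers}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Lift a decorated triangulation of $\Sigma$ to $\wt\Sigma$, and let $\pi$ be the projection of the index sets. By (M1), $\rho(\wt X_j)=X_{\pi(j)}$. By (T1) and Lemma \ref{lem:atomic}, it suffices to prove that
\begin{equation}\label{eq:intertwine}
\rho\circ\wt\fp_{\pi^*Q}=\fp_Q\circ\rho\quad\text{for all generic }Q.
\end{equation}

We first prove \eqref{eq:intertwine} for the spaces $\cX$, when $\Sigma$ satisfies the hypothesis of (M3). Then $\wt\Sigma$ satisfies it too. Pulling back local systems clearly commutes with the shift of special points and with $*$. At a generic point of $\cX_{G,\Sigma}$, the monodromy around a puncture and the finitely many powers of it that occur on $\wt\Sigma$ are regular semisimple, and have the same invariant flags. So pulling back also commutes with passing to the opposite flag. Thus
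\[
\rho(\wt\Phi^*\wt X_j)=\Phi^*X_{\pi(j)}.
\]
This is also an identity of series, since by (T2) the denominators have constant term $1$. By (M3) and (T2), we have $\Phi^*X_i=\fp_-^{-1}(X_i^{-1})$, and likewise upstairs. Hence $\rho\circ\wt\fp_-^{-1}=\fp_-^{-1}\circ\rho$, and Lemma \ref{lem:covering} gives \eqref{eq:intertwine}.

This settles the case of closed $\Sigma$, where $\cP=\cX$. If $\Sigma$ has boundary, attach a triangle to each boundary interval of $\Sigma$ and of $\wt\Sigma$. We obtain a cover $\wt\Sigma^+\to\Sigma^+$ to which the previous paragraph applies. Every index of $\cP_{G,\Sigma}$ is an index of $\cX_{G,\Sigma^+}$. The two forms agree on each pair of indices of which at least one belongs to the set $J$ of unfrozen indices of $\Sigma$. So the wall-crossing automorphisms for $\cP_{G,\Sigma}$ are restrictions of the automorphisms $\fp^J_Q$ for $\cX_{G,\Sigma^+}$, and similarly upstairs. Since $\pi^*(Q_t)=(\pi^*Q)_t$, we obtain \eqref{eq:intertwine} by taking the limit \eqref{eq:freeze}.
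\end{proof}

Let $c$ be a non-trivial arc class or a non-contractible loop, represented so that it turns left or right in each triangle it enters. Take a separate copy of the triangle for each passage of $c$, and glue these copies along the edges crossed by $c$. Call the resulting marked surface $S_c$. If $c$ is an arc, then $S_c$ is a polygon and $c$ joins two distinct sides of it. If $c$ is a loop that turns in both directions, then $S_c$ is an annulus without punctures.

\begin{lem}\label{lem:lift}
There is a finite cover $\wt\Sigma\to\Sigma$ such that $S_c$ is a component of a surface obtained by cutting $\wt\Sigma$ along edges, compatibly with the maps to $\Sigma$.
\end{lem}

\begin{proof}
This is Stallings' argument \cite{Sta}. The dual graph of $S_c$ immerses into the dual graph of $\Sigma$. Add isolated vertices until all the fibers over vertices have the same size. Over each edge, the existing edges define a partial bijection between two fibers, which we extend to a bijection. The component containing the dual graph of $S_c$ is a finite covering graph, and it defines $\wt\Sigma$. Now cut along all the interior edges not crossed by the lift of $c$.
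\end{proof}

\section{Positivity of Wilson lines}\label{sec:lines}

\subsection{A basis from the triangle}
Fix a dominant weight $\lambda$. Let $\Pi$ be a polygon, and let $g$ be the Wilson line from a side $E$ to a side $E'$ whose left end $z$ is not an end of $E$. For $f\in V(\lambda)^*$, put
\[
\varphi_f^\Pi=\langle f,gv_\lambda\rangle .
\]
When $\Pi$ is a triangle $T$, the point $z$ is the vertex opposite to $E$ and $g=b_R$. In this case $b_RU^+$ identifies $\cP_{G,T}$, modulo rescaling of the pinning on the third side, with an open subset of $G/U^+$. In particular, $f\mapsto\varphi^T_f$ is injective.

The functions $\varphi_f^T$ play the role of the half-strands in the cutting trick of \cite{IY}. The construction of bases of representations from theta functions goes back to \cite{GHKK}.

\begin{prop}\label{prop:basis}
There is a basis $\bF_\lambda$ of $V(\lambda)^*$, consisting of weight vectors, such that $\varphi_f^\Pi$ is a theta function for all $f\in\bF_\lambda$ and all $(\Pi,E,E')$ as above.
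\end{prop}

\begin{proof}
Triangulate $\Pi$ by the diagonals from $z$, and let $T$ be the triangle containing $E$. The arc turns right in $T$, and afterwards it only turns left around $z$. Cutting along all the diagonals, we get $q^*g=b_Rb$, where $b\in B^+$ is the product of the left turns. By (M5),
\begin{equation}\label{eq:flag}
q^*\varphi_f^\Pi=\varphi_f^T\cdot m,\qquad bv_\lambda=mv_\lambda,
\end{equation}
where $m$ is a monomial in the coordinates of the other triangles. So Lemma \ref{lem:glue} applies when $f$ is a weight vector.

Let $f$ be a weight vector, and let $\vartheta$ be a theta function occurring in $\varphi^T_f$. It has the same frozen exponents as $\varphi_f^T$. Hence $\vartheta=\psi(b_RU^+)$ for a rational function $\psi$ on $G/U^+$ with $\psi(xhU^+)=h^\lambda\psi(xU^+)$ for $h\in H$. Moreover, $\psi$ is a weight vector for the left action of $H$.

We claim that $\psi$ is regular. Take for $\Pi$ a pentagon, with $z$ the vertex opposite to $E$. By Lemma \ref{lem:glue}, the function
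\[
\vartheta\cdot m=\psi(b_RbU^+)=q^*\psi(gU^+)
\]
is the pull-back of a theta function on $\cP_{G,\Pi}$. So $\psi(gU^+)$ is regular on $\cP_{G,\Pi}$, by (M2). Since $z$ is adjacent to neither end of $E$, the map $gU^+\colon\cP_{G,\Pi}\to G/U^+$ is surjective. If $\psi$ had a pole, then $1/\psi$ would be regular and zero at some point of $G/U^+$, and $\psi(gU^+)$ could not be regular above that point. This proves the claim.

By the Borel--Weil theorem, $\vartheta=\varphi_{f'}^T$ for a weight vector $f'\in V(\lambda)^*$. Thus the space $\{\varphi^T_f\mid f\in V(\lambda)^*\}$ is spanned by the theta functions it contains, and these define $\bF_\lambda$. For an arbitrary $\Pi$, the assertion follows from \eqref{eq:flag} and Lemma \ref{lem:glue}.
\end{proof}

Let $\bB_\lambda$ be the basis of $V(\lambda)$ dual to $\bF_\lambda$, and write $v^*\in\bF_\lambda$ for the element dual to $v\in\bB_\lambda$.

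\subsection{Simple arcs and arbitrary arcs}

\begin{prop}\label{prop:polygon}
Let $g$ be the Wilson line between any two distinct sides $E,E'$ of a polygon $\Pi$. Then $\langle f,gv\rangle$ is theta-positive for all $f\in\bF_\lambda$ and $v\in\bB_\lambda$.
\end{prop}

\begin{proof}
Attach a triangle $T$ to $E'$ to obtain a polygon $\Pi^+$, and prolong the arc by a right turn in $T$. By Proposition \ref{prop:basis}, $\varphi_f^{\Pi^+}$ is a theta function. Cutting along $E'$ gives
\[
q^*\varphi_f^{\Pi^+}=\langle f,g\,b_Rv_\lambda\rangle=\sum_{v\in\bB_\lambda}\langle f,gv\rangle\cdot\varphi^T_{v^*}.
\]
By Lemma \ref{lem:cut}, the left side is a sum of products of a theta function on $\cP_{G,\Pi}$ and a theta function on $\cP_{G,T}$. The $\varphi^T_{v^*}$ are distinct theta functions on $\cP_{G,T}$. Comparing their coefficients proves the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
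Decompose $V$ into irreducible representations, and let $\bB$ be the union of the bases $\bB_\lambda$. A surface that carries an arc class has boundary, so it is not exceptional. Take a cover $\wt\Sigma$ as in Lemma \ref{lem:lift}, and let $\wt c$ be the lift of $c$ in the polygon $S_c$. By Proposition \ref{prop:polygon} and Lemma \ref{lem:glue}, applied with $m=1$, the function $\langle f,g_{\wt c}\,v\rangle$ is theta-positive on $\cP_{G,\wt\Sigma}$. Its image under $\rho$ is $\langle f,g_cv\rangle$, which is theta-positive by Theorem \ref{thm:cover}.
\end{proof}

\section{Positivity of Wilson loops}\label{sec:loops}

A non-contractible loop does not lift to a polygon, so we need one more local model. Let $S$ be an annulus without punctures, triangulated so that every interior edge joins the two boundary circles, and let $\gamma$ be its core. We approximate $\gamma$ by simple Wilson lines that spiral around it. The idea of taking limits of chambers under Dehn twists is taken from the type $A_1$ argument in \cite{MQ}.

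\subsection{The eigenvalues of the monodromy}
Decorate each triangle so that it is adapted to the corner at which $\gamma$ turns, and take this chart as the initial one. Choose an injective homomorphism $\deg\colon N\to\bR$ with $\deg e_i>0$ for all $i$. Let $\bK$ be the field of series $\sum_n a_nX^n$ that have finitely many terms below any given degree. The \emph{leading term} of a series is its term of lowest degree, and this degree makes $\bK$ a complete valued field. It contains $\cR$ and the function field of $\cP_{G,S}$. Each $\fp_Q$ extends to an automorphism of $\bK$ that preserves leading terms.

Let $\sfM\in G(\bK)$ be the monodromy along $\gamma$, in the trivialization at a boundary interval.

\begin{lem}\label{lem:eigen}
Over $\overline{\bK}$, the element $\sfM$ is conjugate to an element $\Lambda\in H(\bK)$ such that
\[
\Lambda^\beta\in X^{\nu(\beta)}(1+\fm)\qquad(\beta\in X^*(H)).
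\]
Here $\nu\colon X^*(H)\to N$ is an injective homomorphism with saturated image, and $\deg\nu(\alpha)<0$ for each positive root $\alpha$.
\end{lem}

\begin{proof}
By (M4), $\sfM$ is conjugate to the product of the Wilson lines of the turns, which are given by (M5). In $V(\lambda)$, divide each factor $\varpi_s^\vee(X_i)$ by its eigenvalue on the lowest weight line. The total scalar removed is $X^{\nu(\lambda)}$, where $\nu$ is linear. The coordinates of $\nu(\lambda)$ on any one interior edge are the numbers $\langle\varpi_s^\vee,w_0\lambda\rangle$. Since $G$ is adjoint, $\nu$ is injective with saturated image.

The remaining matrix has polynomial entries. Modulo $\fm$, the initial factor of each turn becomes the projection $P$ onto the lowest weight line. The rest of the turn becomes a triangular matrix $D$ with $PDP=P$. So the whole product is an idempotent of rank one modulo $\fm$. By Hensel's lemma, $\sfM$ has a simple eigenvalue in $X^{\nu(\lambda)}(1+\fm)$ on $V(\lambda)$, and all its other eigenvalues have larger valuation.

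Conjugate the semisimple part of $\sfM$ to $\Lambda\in H(\overline\bK)$ so that $\Lambda^\alpha$ has valuation at most $0$ for all positive roots $\alpha$. Then $\Lambda^\lambda$ is the simple eigenvalue just found. The dominant weights generate $X^*(H)$, so the formula for $\Lambda^\beta$ follows. For a regular dominant $\lambda$ and a simple root $\alpha$, comparing $\Lambda^{\lambda-\alpha}$ with $\Lambda^\lambda$ gives $\deg\nu(\alpha)<0$. Hence $\Lambda$ is regular, and $\sfM$ is semisimple.
\end{proof}

\subsection{Spiralling Wilson lines}
Each triangle has a side on one of the two boundary circles, and both kinds of triangles occur. Hence there is an arc $c_0$ from one circle to the other that turns right once and then left once. Trivialize at its starting interval. Let $\tau$ be the Dehn twist along $\gamma$, in the direction for which $c_k=\tau^k(c_0)$ has Wilson line $\sfM^kg_{c_0}$.

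Apply $\tau^k$ to the initial decorated triangulation. Let $C_k$ be the chamber of the resulting chart, and put $\fp_k=\fp_Q$ for $Q\in C_k$. Modulo a fixed power of $\fm$ there are only finitely many automorphisms $\fp_Q$. We may therefore restrict $k$ to an infinite subsequence along which $\fp_k$ converges. The limit $\fp_\infty$ is an injective endomorphism of $\bK$ that preserves leading terms.

\begin{lem}\label{lem:limit}
\leavevmode
\begin{enumerate}
\item For each dominant $\lambda$ there are generic points $Q_k\in C_k$ converging to $p(\nu(\lambda))$.
\item We have $\fp_\infty(\Lambda^\beta)=X^{\nu(\beta)}$ for all $\beta\in X^*(H)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $w_k=\langle f_\lambda,g_{c_k}v_\lambda\rangle$. In the $k$-th triangulation, $g_{c_k}$ has the form $b_Rb_L\in B^-B^+$. By (M5), $w_k$ is a monomial in the $k$-th chart. It is also a regular function, so (T2) gives
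\begin{equation}\label{eq:monomial}
\fp_k(w_k)=X^{u_k},\qquad p(u_k)\in\overline{C_k}.
\end{equation}

Now write $\sfM=x\Lambda x^{-1}$. Then $w_k=\sum_\beta a_\beta\Lambda^{k\beta}$, summed over the weights of $V(\lambda)$, with $a_\beta$ independent of $k$. The $\Lambda^\beta$ are distinct elements of $\bK$, so $a_\beta\in\bK$. The top coefficient is
\[
a_\lambda=\langle f_\lambda,xv_\lambda\rangle\,\langle f_\lambda,x^{-1}g_{c_0}v_\lambda\rangle .
\]
It is non-zero, because at the generic point of $\cP_{G,S}$ the flags at the special points are opposite to every $\sfM$-invariant flag. By Lemma \ref{lem:eigen},
\[
w_k=\Lambda^{k\lambda}(a_\lambda+\eta_k),\qquad \eta_k\to0 .
\]
Comparing leading exponents gives $u_k=k\nu(\lambda)+n_0$ for large $k$, with $n_0$ independent of $k$. Dividing by $k$ and using \eqref{eq:monomial} proves (1).

Put $y_k=X^{-\nu(\lambda)}\fp_k(\Lambda^\lambda)\in1+\fm$ and $y=\lim y_k$. By \eqref{eq:monomial},
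\[
y_k^k=X^{n_0}/\fp_k(a_\lambda+\eta_k),
\]
which converges along our subsequence. The valuation of $y_k^k-y^k$ is at least that of $y_k-y$, so $y^k$ converges as well. But if $y\neq1$, then $y^k-y^l$ has the same valuation as $y-1$ whenever $k\neq l$. Hence $y=1$. This proves (2) for dominant weights, and therefore for all weights.
\end{proof}

\subsection{The theta expansion of a trace}

\begin{prop}\label{prop:annulus}
The function $f=\tr_V(\gamma)$ is theta-positive on $\cP_{G,S}$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:limit} (2),
\begin{equation}\label{eq:limit-trace}
\fp_\infty(f)=\sum_\beta(\dim V_\beta)X^{\nu(\beta)} .
\end{equation}
Since $f$ is invariant under $\tau$, it is given by the same Laurent polynomial in each of the twisted charts. By (T2), $\fp_k(f)$ is obtained from $f$ by applying some $L_k\in GL(N)$ to the exponents. Write $f=\sum_u a_u\vartheta_u$ using (M2), and fix $u$ with $a_u\neq0$.

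We first show that $\vartheta_u$ is a Laurent polynomial in the eigenvalues. Let $X^n$ occur in $\fp_\infty(\vartheta_u)$. It then occurs in $\fp_k(\vartheta_u)$ for large $k$. By (T5) in the $k$-th chart, $L_k^{-1}n$ is a lattice point of $\Newt(f)$. Along a further subsequence this point is constant, so that
\[
n=\sum_r t_r\,L_k(n_r),\qquad t_r>0,\quad \sum_r t_r=1,
\]
where the $t_r$ are fixed and the $n_r$ are fixed exponents of $f$. Each $L_k(n_r)$ is an exponent of $\fp_k(f)$, so its degree is at least the valuation of $f$. The displayed equality then bounds these degrees from above as well. Thus, for large $k$, every $L_k(n_r)$ is an exponent of \eqref{eq:limit-trace}. Since $\nu$ has saturated image, $n=\nu(\beta)$ for a lattice point $\beta$ in the convex hull of the weights of $V$. By Lemma \ref{lem:limit} (2) and the injectivity of $\fp_\infty$, we conclude that
\[
\vartheta_u=\psi(\Lambda)\quad\text{for some }\psi\in\cO(H).
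\]

Next we show that $\psi$ is $W$-invariant. If $S$ has $l$ special points, then $\cP_{G,S}$ is birational to the quotient of $G\times(G/U^+)^l$ by $G$, where the first factor is the monodromy. The field $\bC(G)$ is algebraically closed in the function field of this product. The field $\bC(G)^G$ of class functions is algebraically closed in $\bC(G)$, because $G$ is connected. The rational function $\vartheta_u=\psi(\Lambda)$ is algebraic over $\bC(G)^G=\bC(H)^W$, so it belongs to this field. Evaluation at $\Lambda$ is injective on $\cO(H)$ because $\nu$ is injective. Hence $\psi$ is $W$-invariant.

In each $W$-orbit, $\deg\circ\,\nu$ takes its smallest value at the dominant weight. So the leading exponent of $\vartheta_u$ is $u=\nu(\mu)$ with $\mu$ dominant. By Lemmas \ref{lem:atomic} and \ref{lem:limit} (1), $a_u$ is the coefficient of $X^{\nu(\mu)}$ in $\fp_k(f)$ for large $k$. By \eqref{eq:limit-trace}, this is the non-negative integer $\dim V_\mu$.
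\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (2) for non-exceptional $\Sigma$]
The case of a contractible loop is trivial. If $\gamma$ always turns in the same direction, it winds around a puncture, and its monodromy preserves the flag there. The trace is then a sum of characters of the $H$-component of the monodromy. These are invertible regular functions, and they are monomials by (M5). By (T2), their exponents lie in the kernel of $p$, so they are theta functions.

Otherwise $S_\gamma$ is an annulus of the kind considered above. Take a cover $\wt\Sigma$ as in Lemma \ref{lem:lift}, and let $\wt\gamma$ be the core of $S_\gamma$. By Proposition \ref{prop:annulus} and Lemma \ref{lem:glue}, $\tr_V(\wt\gamma)$ is theta-positive on $\cP_{G,\wt\Sigma}$. So is $\tr_V(\gamma)=\rho(\tr_V(\wt\gamma))$, by Theorem \ref{thm:cover}.
\end{proof}

\section{Lifting of mutations and once-punctured surfaces}\label{sec:exceptional}

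In this section, surfaces are closed of positive genus, and covers are unbranched at the punctures. There are no frozen indices. We also use the moduli space $\cA$ of decorated twisted local systems for the simply connected cover of $G$. Each seed has coordinates $A_i$ on $\cA$, and the natural map $\cA\to\cX_{G,\Sigma}$ pulls $X_i$ back to $\widehat X_i=\prod_jA_j^{\ve_{ij}}$. Restriction along a cover is again denoted by $\rho$.

When $\Sigma$ has at least two punctures, the construction of \cite{GS19} has the following local form, on $\cA$ and $\cX_{G,\Sigma}$ simultaneously.

\begin{itemize}
\item[(M6)] The seeds of decorated triangulations are connected by flips and changes of decoration. Each of these is a sequence of mutations in the interior of a quadrilateral or a triangle, and depends only on that polygon. The involution $*$ permutes these seeds. If a puncture is the center of a once-punctured triangle, the action of $w_0$ at that puncture is likewise a sequence of mutations in the interior of this punctured triangle. On $\cA$, it rescales the decorated flag by a function of that decorated flag and of the monodromy around the puncture.
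\end{itemize}

In particular, $*$ and the actions of $w_0$ commute with unbranched covers on both spaces, where upstairs $w_0$ acts at all the punctures above the given one.

\subsection{Matched seeds}
A seed $\wt\sfs$ of $\wt\Sigma$ and a seed $\sfs$ of $\Sigma$ are \emph{matched} if there is a surjection $\pi\colon\wt I\to I$ with $\rho(\wt A_j)=A_{\pi(j)}$ and $\rho(\wt X_j)=X_{\pi(j)}$. A decorated triangulation and its lift give a matched pair, and we fix one such pair $(\wt\sfs_0,\sfs_0)$. For any matched pair, the formula for $\widehat X_i$ gives
\begin{equation}\label{eq:sum}
\ve_{\pi(j),k}=\sum_{\pi(l)=k}\wt\ve_{jl}.
\end{equation}
Consider the condition
\begin{equation}\label{eq:sign}
\wt\ve_{ll'}=0\quad\text{and}\quad\wt\ve_{jl}\,\wt\ve_{jl'}\geq0\qquad\text{for all }j,l,l'\text{ with }\pi(l)=\pi(l').
\end{equation}
If it holds, the mutations at the indices of a fiber $\pi^{-1}(k)$ commute. The mutation formulas then show that performing all of them on $\wt\sfs$, and the mutation at $k$ on $\sfs$, produces a matched pair again. We call this step a \emph{lifted mutation}.

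\begin{prop}\label{prop:sign}
If $\Sigma$ has at least two punctures, then every pair $(\wt\sfs,\sfs)$ obtained from $(\wt\sfs_0,\sfs_0)$ by lifted mutations satisfies \eqref{eq:sign}.
\end{prop}

\begin{proof}
Along a path of mutations and relabellings, the separation formula \cite{FZ07} expresses the final variables as $A'_i=A^{\mathbf g_i}F_i(\widehat X)$. The $F$-polynomials $F_i$ have constant term $1$ \cite{GHKK}. Call a pair of paths, leading from one matched pair to another, \emph{compatible} if $\rho(\wt F_j)=F_{\pi(j)}$ for all $j$, as polynomials in the independent variables $X_i$. The separation formula then also gives $\rho(\wt A^{\wt{\mathbf g}_j})=A^{\mathbf g_{\pi(j)}}$.

\emph{Step 1: compatible pairs can be concatenated.}
Suppose that a path with polynomials $F_i$ ends at the coordinates $X'$, and is followed by a path with data $F'_j$ and $\mathbf g'_j=(g'_{ji})_i$. By the separation formula with principal coefficients, the polynomials of the concatenation are
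\[
F''_j(X)=(\text{a monomial})\cdot F'_j(X')\prod_iF_i(X)^{g'_{ji}} .
\]
If both pairs of paths are compatible, then $\rho(\wt F''_j)$ and $F''_{\pi(j)}$ therefore agree up to a monomial. Both are polynomials with constant term $1$, so they are equal.

\emph{Step 2: a compatible pair leads from $(\wt\sfs,\sfs)$ to its translate by $(\wt\Phi,\Phi)$.}
Each mutation sequence in (M6) takes place in the interior of a disk with at most one puncture. As the cover is unbranched, the preimage of this interior is a disjoint union of copies of it. The form vanishes between the interior indices of different copies. Perform the same sequence in every copy. The resulting seeds are matched by (M6). The paths are compatible, since the $F$-polynomials depend only on the part of the exchange matrix indexed by the mutated indices.

Compatibility is also preserved when a pair of paths is translated by $*$ or by an action of $w_0$. Each puncture is the center of a once-punctured triangle in some triangulation: triangulate using the other punctures, and then subdivide the triangle containing it. Since $\Phi$ is the composite of $*$ and the actions of $w_0$, Step 1 yields a compatible pair from $(\wt\sfs_0,\sfs_0)$ to its translate.

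A lifted mutation is compatible in both directions, its only non-trivial polynomials being $1+\wt X_l$ and $1+X_k$ with $\pi(l)=k$. So we may go back from $(\wt\sfs,\sfs)$ to $(\wt\sfs_0,\sfs_0)$, pass to its translate, and follow the translated lifted mutations. This gives the required pair of paths.

\emph{Step 3: comparison of quadratic terms.}
By (M3), the path from $\sfs$ to its translate ends in the chamber $C^-$. Hence $F_i$ is the $F$-polynomial of the theta function with principal coefficients whose $g$-vector is minus the $i$-th basis vector \cite{GHKK}. Fact (T4) holds equally with principal coefficients. So setting $X_i=0$ in $F_i$ gives $1$. Setting all the variables other than $X_i$ and $X_k$ to zero gives the corresponding polynomial of the rank two seed on $\{i,k\}$. Two mutations show that this polynomial is $1+X_i(1+X_k)^{[-\ve_{ik}]_+}$. Thus
\[
F_i\equiv1+X_i+X_i\sum_k[-\ve_{ik}]_+X_k\pmod{\fm^3},
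\]
and the same formula holds on $\wt\Sigma$. By Step 2,
\[
\sum_{\pi(l)=k}[-\wt\ve_{jl}]_+=[-\ve_{\pi(j),k}]_+\qquad\text{for all }j,k.
\]
In view of \eqref{eq:sum}, the numbers $\wt\ve_{jl}$ with $\pi(l)=k$ cannot have both signs. For $k=\pi(j)$ their sum is zero, so they all vanish. This is \eqref{eq:sign}.
\end{proof}

\subsection{Descent to one puncture}

\begin{proof}[Proof of Theorem \ref{thm:unfold}]
If $\Sigma$ has at least two punctures, Proposition \ref{prop:sign} shows by induction that every mutation sequence lifts.

Suppose that $\Sigma$ has one puncture. The fundamental group of the underlying closed surface surjects onto $(\bZ/2)^2$. So $\wt\Sigma$ is dominated by a finite unbranched Galois cover $\widehat\Sigma\to\Sigma$ whose group $K$ is not cyclic. For a subgroup $L\subset K$, put $\Sigma_L=\widehat\Sigma/L$. If $L\neq K$, then $\Sigma_L$ has at least two punctures.

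Start from a decorated triangulation of $\Sigma$ and its lifts. Suppose inductively that we have reached a seed $\sfs$ of $\Sigma$, and seeds $\sfs_L$ of the $\Sigma_L$, by mutating along whole fibers. Write $\widehat\sfs$ for the seed of $\widehat\Sigma$. Suppose also that all the pairs $(\sfs_L,\sfs)$ and $(\widehat\sfs,\sfs_L)$ arise by lifted mutations.

Any two indices of $\widehat\sfs$ above the same index of $\sfs$ differ by an element $\delta\in K$. They therefore lie above the same index of $\sfs_{\langle\delta\rangle}$. Since $\langle\delta\rangle\neq K$, Proposition \ref{prop:sign} applies to $(\widehat\sfs,\sfs_{\langle\delta\rangle})$. It follows that \eqref{eq:sign} holds for $(\widehat\sfs,\sfs)$. By \eqref{eq:sum}, it then holds for every pair $(\sfs_L,\sfs)$. Hence the next mutation of $\sfs$ lifts to all the $\Sigma_L$, and the induction continues. As $\wt\Sigma$ is one of the $\Sigma_L$, the theorem is proved.
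\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (2) for exceptional $\Sigma$]
The first cohomology of the underlying closed surface with coefficients in $\bZ/2$ has dimension at least two. So it contains a non-zero class that vanishes on $\gamma$. In the corresponding unbranched double cover $\wt\Sigma$, the loop $\gamma$ lifts to a closed loop $\wt\gamma$. Since $\wt\Sigma$ has two punctures, $\tr_V(\wt\gamma)$ is universally positive by Section \ref{sec:loops}.

Given a cluster chart $(X_i)$ for $\Sigma$, choose a chart $(\wt X_j)$ as in Theorem \ref{thm:unfold}. Applying $\rho$ to the expression of $\tr_V(\wt\gamma)$ in this chart writes $\tr_V(\gamma)$ as a Laurent polynomial in the $X_i$ with non-negative integer coefficients.
\end{proof}

\end{document}
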